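\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,allcolors=black]{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{\Large \textbf{DE GIORGI'S PROBLEM FOR PHASE TRANSITIONS WITH PRESCRIBED BOUNDARY}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We consider the Allen--Cahn equation on the non-trivial real line bundle over the complement of a codimension two plane in $\R^n$, which is the local model for a diffuse interface with prescribed boundary. We prove that, up to rotation, the entire minimiser is unique if and only if $n\leq3$, and that the corresponding statement for stable solutions fails even in the plane. In all dimensions we show that uniqueness holds under a flatness assumption, and obtain a boundary regularity theorem for nodal sets. As a consequence, the Allen--Cahn approximations to Plateau's problem for any smooth link in $\R^3$ are eventually $C^1$ surfaces with boundary, and their tangent planes converge up to the boundary.
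\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the Allen--Cahn equation for sections of a line bundle:
\begin{equation}\label{eqn: AC}
\begin{cases}
u \text{ is a section of } L\rightarrow\Omega\setminus\Gamma,\\
\varepsilon\Delta u=\dfrac{W'(u)}{\varepsilon}\quad\text{in }\Omega\setminus\Gamma,
\end{cases}
\end{equation}
where $\Omega\subset\R^n$ is open, $\Gamma$ is a smooth submanifold of codimension two, $\varepsilon>0$, $W(s)=\frac14(1-s^2)^2$, and $L$ is a real line bundle whose sections change sign when continued once around $\Gamma$. Since $W$ is even, (\ref{eqn: AC}) is well defined, and it is the Euler--Lagrange equation of
\begin{equation}\label{eqn: energy}
E_\varepsilon(u)=\int\frac{\varepsilon|\nabla u|^2}{2}+\frac{W(u)}{\varepsilon}\,dx.
\end{equation}

The energy (\ref{eqn: energy}) was suggested in \cite{FS90} as an approximation of Plateau's problem: a continuous section must vanish on every small loop around $\Gamma$, so its nodal set spans $\Gamma$. The limit $\varepsilon\rightarrow0$ was analysed in \cite{GL24}, where it is shown in particular that, for $n=3$, minimisers concentrate on a smooth surface of least area with boundary $\Gamma$. This describes the limit, but not the solutions or their nodal sets near $\Gamma$. For that one has to classify the entire solutions obtained by magnifying at scale $\varepsilon$ around a point of $\Gamma$.

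\bigskip

At interior points the analogous classification is the problem of De Giorgi \cite{DG79}. His conjecture on monotone solutions was proved for $n=2$ in \cite{GG98} and for $n=3$ in \cite{AC00}, and disproved for $n\geq9$ in \cite{dPKW11}. For minimisers the picture is complete: they are one-dimensional if $n\leq7$ by \cite{S09}, and need not be if $n\geq8$ by \cite{LWW17}. For interfaces with boundary, a two-dimensional theory was recently developed in \cite{BdPG26}. The open directions listed there include statements of De Giorgi type and the role of stability, regularity up to the prescribed boundary, and the passage to higher dimensions.

\bigskip

In this paper we solve the De Giorgi problem for minimisers of (\ref{eqn: energy}) in every dimension, finding that the critical dimension is four in place of eight. We also show that the version for stable solutions is false, and prove boundary regularity for the nodal sets of minimisers. The main obstacle is that sections of $L$ cannot be ordered, so there is no comparison principle between solutions in any region that surrounds $\Gamma$. We therefore use barriers only in thin cylinders which avoid $\Gamma$. These locate the nodal set up to an error of order $\dist(\,\cdot\,,\Gamma)^{1/2}$, and we remove this error by comparing $|u|$ with its own reflections.

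\bigskip

For sharp interfaces, the counterparts of our regularity results are the theorems of \cite{A75} and, for oriented area minimising hypersurfaces, \cite{HS79}. The problem approximated by (\ref{eqn: energy}) is unoriented, and it is classical that this problem need not have a smooth solution in $\R^4$, because the projective plane bounds no compact manifold. We show that this obstruction produces a new entire minimiser.

\subsection{Notation}

The following conventions are used in all sections:

\begin{itemize}
\item Points of $\R^n$, $n\geq2$, are written $x=(x_1,x_2,y)$ with $y\in\R^{n-2}$. We set $z=x_1+ix_2=re^{i\theta}$ and $x'=(x_1,y)$. The first two coordinate vectors are $e_1,e_2$, and $B_R=B_R(0)$.

\item We set $P=\{r=0\}$ and $H=\{x_2=0,\ x_1\geq0\}$. For $\alpha\in(0,2\pi]$ we write $S_\alpha=\{r>0,\ 0<\theta<\alpha\}$, so that $S_\pi$ is a half-space and $S_{2\pi}=\R^n\setminus H$.

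\item On a simply connected open set disjoint from $\Gamma$, a section $u$ is represented by a real function, unique up to sign, which we call a branch. The function $|u|$ is globally defined, as is the nodal set
$$Z=Z(u)=\Gamma\cup\{u=0\}.$$

\item We write $g(s)=\tanh(s/\sqrt2)$, which solves $g''=W'(g)$. The letters $c$ and $C$ denote positive constants that may change from line to line.
\end{itemize}

\subsection{Setting}\label{subsec: setting}

We always assume the following:

\begin{enumerate}
\item[(A1)] $\Gamma$ is a smooth, relatively closed submanifold of $\Omega$ of codimension two, and $L$ is a real line bundle over $\Omega\setminus\Gamma$, with a metric and its flat metric connection, having holonomy $-1$ on every small normal circle of $\Gamma$.

\item[(A2)] Solutions of (\ref{eqn: AC}) are smooth in $\Omega\setminus\Gamma$ and satisfy $|u|\leq1$.
\end{enumerate}

By Proposition \ref{prop: expansion} in Appendix \ref{sec: expansion}, $|u|$ extends continuously by zero to $\Gamma$. A solution is a \emph{minimiser} if no $H^1$ perturbation with compact support in $\Omega\setminus\Gamma$ lowers its energy on that support. It is \emph{stable} if the second variation of (\ref{eqn: energy}) is non-negative for all such perturbations.

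\begin{rem}
Wirtinger's inequality on normal circles shows that $|\varphi|/\dist(\,\cdot\,,\Gamma)$ is locally square integrable for every $H^1$ section $\varphi$. Such sections can therefore be cut off near $\Gamma$, and neither definition changes if the perturbations are allowed to reach $\Gamma$.
\end{rem}

We take $\varepsilon=1$ whenever $\varepsilon$ is not mentioned. A solution is \emph{entire} if $\Omega=\R^n$ and $\Gamma=P$; it is then a function of $(r,\theta,y)$ which changes sign when $\theta$ increases by $2\pi$. Suppose that $u_j$ are solutions on balls exhausting $\R^n$, with $\Gamma_j\rightarrow P$ locally smoothly. By interior estimates a subsequence converges in $C^2_{\mathrm{loc}}(\R^n\setminus P)$ to an entire solution, which is a minimiser if the $u_j$ are. By Fubini's theorem, entire minimisers and entire stable solutions remain so when a dummy variable is added to $y$.

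\bigskip

The method of sub- and supersolutions gives a solution of $\Delta u=W'(u)$ on $S_\alpha$ which is independent of $y$, takes values in $(0,1)$ and vanishes continuously on $\partial S_\alpha$. It is unique by Lemma \ref{lem: comparison} below, and hence symmetric about $\theta=\alpha/2$. For $\alpha=2\pi$ and $\alpha=2\pi/3$, odd reflection thus produces entire solutions, denoted by $U$ and $Y$ respectively. The nodal set of $U$ is $H$, and that of $Y$ consists of three half-hyperplanes. We call an entire solution \emph{standard} if it equals $\pm U$ after a rotation about $P$. By Hopf's lemma and the superharmonicity of $U$ in $S_{2\pi}$,
\begin{equation}\label{eqn: nondegeneracy}
\begin{cases}
\partial_\theta U\neq0 & \text{on } H\setminus P,\\
U\geq c\,r^{1/2}\sin(\theta/2) & \text{in } S_{2\pi}\cap\{r<1\}.
\end{cases}
\end{equation}

We will use four known facts about real valued solutions with $|u|\leq1$:

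\begin{enumerate}
\item[(F1)] If $u$ has no zeros in $B_R(x)$, then $1-|u(x)|\leq Ce^{-cR}$; see e.g.~\cite{BCN97}.

\item[(F2)] (\cite{CC95}.) If $u$ is a minimiser in $B_R(x)$, $u(x)=0$ and $R\geq C$, then both $\{u>\frac12\}$ and $\{u<-\frac12\}$ have volume at least $cR^n$ in $B_R(x)$.

\item[(F3)] (\cite{M79,CC95}.) Minimisers of $E_{\varepsilon_j}$ in an open set, with $\varepsilon_j\rightarrow0$, subconverge in $L^1_{\mathrm{loc}}$ to $1_A-1_{A^c}$, where $A$ minimises perimeter under compactly supported changes. Their zero sets converge to $\partial A$ locally in Hausdorff distance.

\item[(F4)] (\cite[Theorem 2.1]{S09}.) For a unit vector $\nu$ let $K(l,\nu)=\{|x\cdot\nu|<l,\ |x-(x\cdot\nu)\nu|<l\}$. There are dimensional constants $0<\eta_1<\eta_2<1$, and for each $h_0>0$ a constant $\eta_0>0$, with the following property. If $u$ is a minimiser in $K(l,\nu)$, $u(0)=0$, and its zeros there satisfy $|x\cdot\nu|<h$, where $h_0\leq h\leq\eta_0l$, then for some unit vector $\tilde\nu$ its zeros in $K(\eta_2l,\tilde\nu)$ satisfy $|x\cdot\tilde\nu|<\eta_1h$.
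\end{enumerate}

We also use the compactness of perimeter minimising sets, and the smoothness of their boundaries in $\R^3$; see \cite{G84}.

\subsection{Main results}

Our first result holds in all dimensions:

\begin{thm}\label{thm: 1}
Let $n\geq2$. There is $\delta_0=\delta_0(n)>0$ such that the following holds for every entire solution $u$:
\begin{enumerate}
\item If $\dist(x,H)/r\rightarrow0$ as $r\rightarrow\infty$, uniformly over $x\in Z(u)$, then $u=\pm U$.

\item If $u$ is a minimiser, and there are $R_j\rightarrow\infty$ and unit vectors $\nu_j\perp P$ with
$$Z(u)\cap B_{R_j}\subset\{|x\cdot\nu_j|\leq\delta_0R_j\},$$
then $u$ is standard.
\end{enumerate}
\end{thm}

Part 1 requires neither minimality nor an energy bound. Without any assumption on the nodal set, the answer depends on the dimension:

\begin{thm}\label{thm: 2}
The following holds:
\begin{enumerate}
\item For $n=2,3$, the entire minimisers are precisely the standard solutions.
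\item For each $n\geq4$, there is an entire minimiser which is not standard.
\item For each $n\geq2$, the non-standard entire solution $Y$ is stable.
\end{enumerate}
\end{thm}

\begin{rem}
The minimiser in part 2 is not explicit, although by Theorem \ref{thm: 1} it is not flat at any large scale. We do not classify stable or finite index solutions; part 3 shows that any such classification must allow for triple junctions.
\end{rem}

We then return to the limit $\varepsilon\rightarrow0$. For compact $\Gamma\subset\R^n$, $n\geq3$, the \emph{spanning bundle} is the bundle whose holonomy on a loop is given by its linking number mod $2$ with $\Gamma$. It is trivial outside a large ball, so sections of finite energy exist. The direct method and truncation give a section of least energy satisfying (A2), which we call a \emph{global minimiser}.

\begin{thm}\label{thm: 3}
The following holds:
\begin{enumerate}
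\item Let $n\geq2$, and let $u_j$ be minimisers of $E_{\varepsilon_j}$ in $\Omega\setminus\Gamma$, with $\varepsilon_j\rightarrow0$ and $Z(u_j)\rightarrow\Sigma$ locally in Hausdorff distance. Suppose that $p\in\Gamma$ and that, for some unit vector $\nu$,
\begin{equation}\label{eqn: flat point}
\liminf_{s\rightarrow0}\ \frac1s\sup_{x\in\Sigma\cap B_s(p)}|(x-p)\cdot\nu|=0.
\end{equation}
Then for each $\eta>0$ there is a neighbourhood of $p$ in which, for all large $j$, $Z(u_j)$ is a $C^1$ hypersurface with boundary $\Gamma$ whose unit normal is within $\eta$ of $\pm\nu$.

\item Let $\Gamma\subset\R^3$ be a smooth compact link, and let $u_\varepsilon$ be global minimisers on the spanning bundle. For all small $\varepsilon$, $Z(u_\varepsilon)$ is a compact $C^1$ surface with boundary $\Gamma$. Moreover, every subsequential limit of these surfaces satisfies (\ref{eqn: flat point}) at each point of $\Gamma$.
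\end{enumerate}
\end{thm}

In part 2 the limit, $\Sigma$, is a smooth solution of Plateau's problem by \cite{GL24}. Theorem \ref{thm: 3} and its proof then show that $T_{x_j}Z(u_{\varepsilon_j})\rightarrow T_x\Sigma$ whenever $x_j\in Z(u_{\varepsilon_j})$ and $x_j\rightarrow x$, including when $x\in\Gamma$. No convexity assumption on $\Gamma$ is needed.

\bigskip

Section \ref{sec: general} treats arbitrary solutions and proves Theorem \ref{thm: 1} part 1. Section \ref{sec: minimisers} contains all of the results on minimisers. Appendix \ref{sec: expansion}, which is independent of the rest of the paper, gives the expansion of a solution at $\Gamma$, and Appendix \ref{sec: stable} proves the stability of $Y$.

\section{Nodal sets in general}\label{sec: general}

No minimality is assumed in this section. We begin with a comparison principle for positive solutions, in the spirit of the uniqueness results of \cite{BCN97}:

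\begin{lem}\label{lem: comparison}
Let $S$ be congruent to some $S_\alpha$, and let $a\in C(\overline S;[0,1])$ be a positive solution of $\Delta a=W'(a)$ in $S$. Let $D\subset S$ be open, and let $b\in C(\overline D;[0,1])$ solve the same equation in $D\cap\{b>0\}$. If $b\leq a$ on $\partial D$, then $b\leq a$ in $D$.
\end{lem}

\begin{proof}
By (F1) we have $a\geq\frac12$ at a large fixed distance from $\partial S$. Chaining Harnack's inequality, for each $\eta>0$ we obtain $c_\eta>0$, independent of $a$, with
\begin{equation}\label{eqn: lower bound}
a\geq c_\eta\quad\text{where }\dist(\,\cdot\,,\partial S)\geq\eta.
\end{equation}
Choose affine functions $l_1,l_2$ with unit gradients such that $\partial S\subset\{l_1l_2=0\}$, and set
$$\chi(s)=e^{-\sqrt{s^2+\eta^2}},\qquad\zeta=1+\chi(l_1)+\chi(l_2).$$
For $\eta\leq1$ we have $\chi''\leq1$ on $\R$ and $\chi''\leq1-c/\eta$ on $[-\eta,\eta]$. Fixing $\eta$ small, we get $\Delta\zeta+\zeta\leq5$ everywhere and $\Delta\zeta+\zeta\leq-1$ within distance $\eta$ of $\partial S$. With $\mu=c_\eta^3/3$, the function $\Psi=a+\mu\zeta\geq\mu$ therefore satisfies
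$$(\Delta+1-3a^2)\Psi\leq-2a^3+\mu(\Delta\zeta+\zeta)\leq-\mu\quad\text{in }S.$$

Suppose that $M=\sup_D(b-a)/\Psi>0$, and let $f=b-a-M\Psi$, so that $\sup_Df=0$. Where $b>a$ we have
$$\Delta(b-a)=(a^2+ab+b^2-1)(b-a)\geq(3a^2-1)(b-a),$$
and hence $\Delta f\geq M\mu-2|f|$. Given $0<\sigma<M\mu$, choose $x_0\in D$ with $f(x_0)>-\sigma$, and let $\bar x$ maximise $f-\sigma|x-x_0|^2$ over $\overline D$. Then $f(\bar x)>-\sigma$, so $b(\bar x)>a(\bar x)$ and $\bar x\in D$. It follows that $2n\sigma\geq\Delta f(\bar x)\geq M\mu-2\sigma$, which is false for small $\sigma$.
\end{proof}

Lemma \ref{lem: comparison} applies to $|u|$, and so it is insensitive to the twisting of $L$. This gives the following principle; for half-space theorems in the real valued case we refer to \cite{HLSWW21}.

\begin{lem}\label{lem: support}
Let $u$ be a solution in $\R^n\setminus\Gamma$, and let $S$ be an open half-space disjoint from $Z(u)$. If $\partial S$ contains a point $x_0\in Z(u)\setminus\Gamma$, then $\Gamma\subset\partial S$.
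\end{lem}

\begin{proof}
Let $\mathcal R$ be the reflection in $\partial S$, and set $a=|u|$ and $b=|u|\circ\mathcal R$. These agree on $\partial S$, so $b\leq a$ in $S$ by Lemma \ref{lem: comparison}. On a small ball $B$ centred at $x_0$, take the branch of $u$ which is positive in $B\cap S$, and let $\tilde u=u\circ\mathcal R$. The function $w=u+\tilde u$ is non-negative in $B\cap S$, and so in all of $B$ by symmetry. As
$$\Delta w=(u^2-u\tilde u+\tilde u^2-1)w\quad\text{and}\quad w(x_0)=0,$$
the strong maximum principle gives $w=0$ in $B$. Now $a^2-b^2$ is real analytic on $S\setminus\mathcal R\Gamma$, which is connected because $\Gamma$ has codimension two. Thus $b=a>0$ throughout $S$. Since $b$ vanishes on $\mathcal R\Gamma$, neither $\Gamma$ nor $\mathcal R\Gamma$ meets $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: 1} part 1]
Let $e\perp P$ be a unit vector with $e\cdot e_1<0$. By hypothesis $r$ is bounded on $Z\cap\{x\cdot e\geq0\}$, so $d=\sup_Zx\cdot e$ is finite. Suppose that $d>0$. Translating in $y$ along a maximising sequence and passing to a limit, we obtain an entire solution which vanishes at a point of $\{x\cdot e=d\}$. By (\ref{eqn: lower bound}) it has no zeros in $\{x\cdot e>d\}$. Lemma \ref{lem: support} gives $P\subset\{x\cdot e=d\}$, which is absurd.

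Hence $Z\subset\{x\cdot e\leq0\}$ for all such $e$, which means that $Z\subset H$. Every circle around $P$ contains a zero, so $Z=H$. Applying Lemma \ref{lem: comparison} in $S_{2\pi}$ to $|u|$ and $|U|$, in both orders, we conclude that $u=\pm U$.
\end{proof}

\section{Nodal sets of minimisers}\label{sec: minimisers}

\subsection{Rigidity under flatness}

We first record the form in which we use the interior theory of \cite{S09}:

\begin{lem}\label{lem: interior}
There is $\delta_1=\delta_1(n)>0$ such that the following holds for $\delta\leq\delta_1$, a unit vector $\nu$, and a real valued minimiser $u$ with $u(0)=0$:
\begin{enumerate}
\item If $u$ is defined in $B_l$ and its zeros satisfy $|x\cdot\nu|\leq\delta l$, then they satisfy $|x\cdot\nu|\leq C\delta|x|+C$.
\item If $u$ is defined in $\R^n$ and $|x\cdot\nu|-\delta|x|$ is bounded above on its zero set, then $u=\pm g(x\cdot\tilde\nu)$ for a unit vector $\tilde\nu$ with $|\tilde\nu-\nu|\leq C\delta$.
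\end{enumerate}
\end{lem}

\begin{proof}
For part 1, set $l_k=\eta_2^kl/2$ and $h_k=2\eta_1^k\delta l$, and apply (F4) repeatedly, with lower threshold $1$, until the first index for which $h_k<1$. This gives unit vectors $\nu_k$, with $\nu_0=\nu$, such that the zeros in $K(l_k,\nu_k)$ satisfy $|x\cdot\nu_k|<h_k$. By (F2), $u$ has opposite signs on the two sides of each of these slabs, so every segment crossing the slab contains a zero. After choosing signs, this forces $|\nu_{k+1}-\nu_k|\leq Ch_k/l_k$, and so $|\nu_k-\nu|\leq C\delta$. The estimate at a zero $x$ follows by using the last of the balls $B_{l_k}$ which contains $x$; it is trivial if there is none.

For part 2, we run the same iteration from $l\rightarrow\infty$. The final radii tend to infinity because $\eta_1<\eta_2$, so the zero set lies in a slab of half-width $1$. Now (F4) applies at large scales with any threshold $h_0>0$, and the same argument puts the zero set in a slab of half-width $h_0$. It therefore lies in a hyperplane, across which $u$ changes sign by (F2). Lemma \ref{lem: comparison} identifies $u$ on each side, and the bound on $\tilde\nu$ follows from the hypothesis.
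\end{proof}

Let $\nu\perp P$ be a unit vector. We say that a minimiser in $B_R\setminus\Gamma$ is \emph{$\delta$-flat in $B_R$ in direction $\nu$} if
$$Z(u)\cap B_R\subset\{|x\cdot\nu|\leq\delta R\}$$
and $\Gamma$ agrees in $B_R$ with a graph $\{z=\gamma(y),\ |y|<R\}$, where $\gamma(0)=0$, $\nabla\gamma(0)=0$ and $|\nabla^2\gamma|\leq\delta^2/R$. In particular $\Gamma\cap B_R\subset\{r\leq\delta^2R\}$. The holonomy forces a flat nodal set to lie on one side of $\Gamma$:

\begin{lem}\label{lem: one side}
Let $u$ be $\delta$-flat in $B_R$ in direction $e_2$, where $R^{-1/2}\leq\delta$ and $\delta$ is sufficiently small. After possibly replacing $x_1$ by $-x_1$, we have
$$Z\cap B_{R/2}\subset\{x_1\geq-C\delta R\},$$
and there is a point of $Z\cap B_R$ above each $x'$ with $|x'|<R/2$ and $x_1>\delta R$.
\end{lem}

\begin{proof}
The convex sets $B^\pm=B_R\cap\{\pm x_2>\delta R\}$ avoid $Z$, and the convex sets $D^\pm=B_R\cap\{\pm x_1>\delta^2R\}$ avoid $\Gamma$. A branch of $u$ on $D^+$ has constant sign on each of $D^+\cap B^+$ and $D^+\cap B^-$, and likewise for $D^-$. The holonomy on the circle $\{r=R/2,\ y=0\}$ is $-1$, so these two signs differ for exactly one of $D^+$ and $D^-$, say for $D^+$. This gives the second claim. In $D^-$, one of the sets $\{u>0\}$ and $\{u<0\}$ lies in $\{|x_2|\leq\delta R\}$. By (F2), for large $C$ no ball of radius $C\delta R$ contained in $D^-$ is centred at a zero, which gives the first claim.
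\end{proof}

The next proposition is the boundary version of (F4). Its proof follows the compactness scheme of \cite{S09}.

\begin{prop}\label{prop: improvement}
There are dimensional constants $\rho\in(0,\frac14)$ and $\delta_0,C>0$ with the following property. If $u$ is $\delta$-flat in $B_R$ in direction $\nu$, and $R^{-1/2}\leq\delta\leq\delta_0$, then there is a unit vector $\tilde\nu\perp P$ with $|\tilde\nu-\nu|\leq C\delta$ and
$$Z\cap B_{\rho R}\subset\{|x\cdot\tilde\nu|\leq\tfrac12\delta\rho R\}.$$
\end{prop}

\begin{proof}
It suffices to find $\rho$ and $C$ such that every sequence of minimisers as in the statement, with $\delta\rightarrow0$, satisfies the conclusion along a subsequence. We suppress the index, take $\nu=e_2$, and orient $x_1$ as in Lemma \ref{lem: one side}. Note that $\delta R\geq R^{1/2}\rightarrow\infty$. In the coordinates
$$\xi=\frac{x'}{R},\qquad s=\frac{x_2}{\delta R},$$
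the sets $Z\cap B_R\cap\{|\xi|\leq\frac14\}$ subconverge in Hausdorff distance to a compact set
$$Z_\infty\subset\{|\xi|\leq\tfrac14,\ \xi_1\geq0,\ |s|\leq1\},$$
while $\Gamma$ converges to $P_\infty=\{\xi_1=s=0\}$. We apply Lemma \ref{lem: interior} part 1 in balls of radius comparable to $R$ which avoid $\Gamma$; its additive constant disappears on division by $\delta R$. Together with Lemma \ref{lem: one side}, this shows that above $\{|\xi|<\frac14,\ \xi_1>0\}$ the set $Z_\infty$ is the graph of a locally Lipschitz function $h$.

\bigskip

\noindent\emph{Claim. Let $q$ be a quadratic polynomial, and suppose that $s-q(\xi)$, restricted to $Z_\infty$, has a local maximum at $(\bar\xi,\bar s)\notin P_\infty$, where $|\bar\xi|<\frac14$. Then $\Delta q\geq0$.}

\bigskip

Suppose that $\Delta q<0$. After adding a constant and a small multiple of $|\xi-\bar\xi|^2$ to $q$, we may assume that $q(\bar\xi)=\bar s$ and that, for some $\eta>0$,
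$$s\leq q(\xi)-\eta|\xi-\bar\xi|^2\quad\text{on }Z_\infty\cap K,\qquad K=\{|\xi-\bar\xi|\leq a,\ |s-\bar s|\leq b\}.$$
Here we choose $K\subset\{|\xi|<\frac14\}\setminus P_\infty$, and then decrease $a$ so that $|q-\bar s|\leq b/4$ on $K$ and $\tau=\eta a^2/2\leq b/8$. We also regard $K$ as a cylinder in the $x$ variables. Far along the sequence it avoids $\Gamma$, so $u$ has a branch on $K$. The set
$$K^+=K\cap\{s\geq q(\xi)-\eta|\xi-\bar\xi|^2+\tau/2\}$$
is compact, connected and disjoint from $Z_\infty$. In the $x$ variables its distance from $Z$ is therefore at least $c\delta R\geq cR^{1/2}$. By (F1) we may choose the branch so that
\begin{equation}\label{eqn: upper region}
u\geq1-R^{-2}\quad\text{on }K^+.
\end{equation}

For $t\in[-\tau,2b]$ let $d_t$ be the signed Euclidean distance, in the $x$ variables, to the hypersurface $\{s=q(\xi)+t\}$, taken positive above it. Near $K$ this hypersurface has slope $O(\delta)$ and curvature $O(\delta/R)$. Thus $d_t$ is smooth on $K$ and, uniformly in $t$,
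$$d_t=(1+o(1))\,\delta R\,(s-q(\xi)-t),\qquad\Delta d_t=(-\Delta q+o(1))\frac{\delta}{R}\geq cR^{-3/2}.$$
The function $\phi_t=g(d_t)-R^{-2}$ is a strict subsolution on $K$. Indeed,
$$\Delta\phi_t-W'(\phi_t)=g'(d_t)\Delta d_t+\big(W'(g(d_t))-W'(g(d_t)-R^{-2})\big).$$
Where $|g(d_t)|\geq\frac34$ both terms are positive. Elsewhere the first is at least $cR^{-3/2}$ and the second is $O(R^{-2})$.

At points of $K$ with $s\leq q+t-\tau/2$ we have $d_t\leq-cR^{1/2}$, and so $\phi_t<-1\leq u$. For $t=2b$ this covers all of $K$, and for every $t$ it covers the bottom face. The remaining points of $\partial K$ lie on the top face, or on the lateral face with $s>q-3\tau/2$. In either case they belong to $K^+$, where $\phi_t<u$ by (\ref{eqn: upper region}). Hence $\phi_t<u$ on $\partial K$ for all $t$. A strict subsolution cannot touch $u$ from below at an interior point, so on decreasing $t$ from $2b$ we obtain $\phi_{-\tau}<u$ in $K$. But $\phi_{-\tau}>0$ on a fixed neighbourhood of $(\bar\xi,\bar s)$, which is a limit of zeros of $u$. This contradiction proves the claim.

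\bigskip

The claim and its mirror image under $s\mapsto-s$ show that $h$ is harmonic in the viscosity sense, and hence harmonic. To control it at the boundary, fix $\xi^0$ with $\xi^0_1=0$ and $|\xi^0|\leq\frac18$, and let
$$q(\xi)=64\big(|\xi-\xi^0|^2+n\,\xi_1(1-\xi_1)\big).$$
Then $\Delta q<0$. On $Z_\infty$ we have $q\geq0$, and $q\geq1$ where $|\xi|=\frac14$. A positive maximum of $s-q$ over $Z_\infty$ would thus occur at a point with $|\xi|<\frac14$ and $s>0$, contrary to the claim. So $s\leq q$ on $Z_\infty$, and similarly $-s\leq q$. Varying $\xi^0$ gives $|s|\leq C\xi_1$ on $Z_\infty\cap\{|\xi|\leq\frac18\}$.

Consequently $h$ extends, by odd reflection in $\xi_1$, to a harmonic function on $\{|\xi|<\frac18\}$ which is bounded by $1$. With $\beta=\partial_1h(0)$ we obtain
$$|\beta|\leq C,\qquad|s-\beta\xi_1|\leq C|\xi|^2\quad\text{on }Z_\infty\cap\{|\xi|\leq\tfrac1{16}\},$$
for a dimensional constant $C$. Choose $\rho<\frac1{16}$ with $C\rho\leq\frac14$. By Hausdorff convergence, the conclusion eventually holds with $\tilde\nu$ the normalisation of $e_2-\beta\delta e_1$.
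\end{proof}

We now iterate. Under the hypotheses of Proposition \ref{prop: improvement}, set
\begin{equation}\label{eqn: iteration}
R^{(k)}=\rho^kR,\qquad\delta^{(k)}=\max\{2^{-k}\delta,\ (R^{(k)})^{-1/2}\}.
\end{equation}
As long as $R^{(k)}\geq\delta_0^{-2}$, induction shows that $u$ is $\delta^{(k)}$-flat in $B_{R^{(k)}}$ in some direction $\nu^{(k)}$; the condition on $\Gamma$ persists because $\rho<\frac14$. Summing the changes of direction gives $|\nu^{(k)}-\nu|\leq C\delta+C(R^{(k)})^{-1/2}$. Using the smallest of these balls that contains a given point, we deduce that
\begin{equation}\label{eqn: height}
|x\cdot\nu|\leq C\delta|x|+C|x|^{1/2}\quad\text{for all }x\in Z\cap B_R.
\end{equation}
(For $|x|\leq\delta_0^{-2}$ this is trivial.)

\begin{proof}[Proof of Theorem \ref{thm: 1} part 2]
Apply (\ref{eqn: iteration}) with $R=R_j$ and $k=k_j$, where $k_j\rightarrow\infty$ so slowly that $\rho^{k_j}R_j\rightarrow\infty$. After renaming the radii, passing to a subsequence and rotating about $P$, we may assume that $u$ is $\delta_j$-flat in $B_{R_j}$ in direction $e_2$, with $R_j^{-1/2}\leq\delta_j\rightarrow0$. For any $p\in P$ and large $j$, the translate $u(p+\,\cdot\,)$ is then $2\delta_j$-flat in $B_{R_j/2}$. Letting $j\rightarrow\infty$ in (\ref{eqn: height}), with $p$ the projection of $x$ to $P$, gives
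$$|x_2|\leq Cr^{1/2}\quad\text{for all }x\in Z.$$

As in the proof of Lemma \ref{lem: one side}, on one of the half-spaces $\{\pm x_1>0\}$ a branch of $u$ has the same sign above and below the region $\{|x_2|\leq Cr^{1/2}\}$. After a rotation by $\pi$, this half-space is $\{x_1<0\}$. If $x\in Z$ and $x_1=-l\leq-1$, then in $B_l(x)$ one of $\{u>0\}$ and $\{u<0\}$ lies in a slab of width $Cl^{1/2}$, and (F2) gives $l\leq C$. Thus $\dist(x,H)\leq C(1+r^{1/2})$ on $Z$, and part 1 applies.
\end{proof}

\subsection{The critical dimension}

We first show that flatness is automatic when $n=3$. Call a closed set $\Sigma\subset\R^3$ containing $P$ a \emph{minimising interface} if there is a measurable section of $L$ over $\R^3\setminus P$, of unit length, with the following property: on every open half-space disjoint from $P$, its branches are of the form $1_A-1_{A^c}$, where $A$ minimises perimeter and $\partial A$ coincides with $\Sigma$ in that half-space. Then $\Sigma\setminus P$ is a smooth embedded minimal surface. By (F3), if $\varepsilon_j\rightarrow0$ and $\Gamma_j\rightarrow P$, the nodal sets of minimisers of $E_{\varepsilon_j}$ on balls exhausting $\R^3$ subconverge to a minimising interface.

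\begin{prop}\label{prop: cone}
If $\Sigma\subset\R^3$ is a minimising interface, then there are $R_j\rightarrow\infty$ such that $\Sigma/R_j$ converges, locally in Hausdorff distance, to a half-plane bounded by $P$.
\end{prop}

\begin{proof}
In a compact convex set disjoint from $P$, minimality bounds the area of $\Sigma$ by the area of the boundary of that set. Exhausting four half-balls, we get
\begin{equation}\label{eqn: area}
\mathcal H^2(\Sigma\cap B_R(p))\leq CR^2\quad\text{for all }p\in P,\ R>0.
\end{equation}

Next we control $\Sigma$ near $P$ by testing the first variation with the gradient of the distance to the boundary, as in \cite{A75} (see \cite[Proposition 2]{MTTW24} for a diffuse version). Let $N_r,N_\theta,N_y$ be the components of the unit normal of $\Sigma$ in cylindrical coordinates. Let $\eta_\sigma=\eta_\sigma(r)$ be non-decreasing, equal to $0$ for $r\leq\sigma$ and to $1$ for $r\geq2\sigma$, with $\eta_\sigma'\leq C/\sigma$. For non-negative $\varphi\in C_c^1(\R^3)$, the vector field $\varphi\eta_\sigma\nabla r$ gives
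$$0=\int_\Sigma\varphi\eta_\sigma'|\nabla^\Sigma r|^2+\varphi\eta_\sigma\frac{N_r^2+N_y^2}{r}+\eta_\sigma\nabla^\Sigma\varphi\cdot\nabla r\;d\mathcal H^2.$$
Letting $\sigma\rightarrow0$, we see that $(N_r^2+N_y^2)/r$ is integrable on bounded parts of $\Sigma$. Since
$$\nabla^\Sigma\eta_\sigma\cdot x=\eta_\sigma'\,\big(r-rN_r^2-yN_rN_y\big),$$
the integral of $|\varphi\,\nabla^\Sigma\eta_\sigma\cdot x|$ tends to zero with $\sigma$. Testing with $\varphi\eta_\sigma x$ therefore gives $\int_\Sigma\operatorname{div}_\Sigma(\varphi x)\,d\mathcal H^2=0$. This yields the usual monotonicity identity,
$$\frac{\mathcal H^2(\Sigma\cap B_t)}{t^2}-\frac{\mathcal H^2(\Sigma\cap B_s)}{s^2}=\int_{\Sigma\cap(B_t\setminus B_s)}\frac{(x\cdot N)^2}{|x|^4}\,d\mathcal H^2\qquad(0<s<t).$$

By compactness, $\Sigma/R_j$ converges to a minimising interface $\Sigma'$ for some $R_j\rightarrow\infty$. The area measures converge away from $P$, and by (\ref{eqn: area}) no area concentrates on $P$. Hence the area ratios of $\Sigma'$ are constant, and the identity, applied to $\Sigma'$, shows that it is a cone.

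The intersection of $\Sigma'\setminus P$ with the unit sphere consists of finitely many disjoint geodesics. Each is either a meridian joining the two points of $P\cap\partial B_1$, or a great circle avoiding them. A small loop around one of these points has holonomy $-1$, so the number of meridians is odd. In particular there is at least one, and disjointness excludes the great circles. Thus $\Sigma'$ is a union of an odd number of half-planes bounded by $P$.

If there were three or more, two adjacent ones would bound a wedge of angle $2\beta\leq2\pi/3$. Let $e\perp P$ be its unit bisector, and reverse the phase in the part of the wedge where $\sigma<x\cdot e<1$ and $|y|<T$. This change is compactly supported in $\{x\cdot e>0\}$, and it changes the area by at most
$$\frac{4T}{\cos\beta}\big((1+\sigma)\sin\beta-(1-\sigma)\big)+C.$$
This is negative for small $\sigma$ and large $T$, contradicting minimality.
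\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: 2} part 1]
Let $u$ be an entire minimiser. Adding a dummy variable if necessary, we assume that $n=3$. The sections $u(\,\cdot\,/\varepsilon)$ are minimisers of $E_\varepsilon$, so the sets $\varepsilon Z(u)$ converge to a minimising interface along some sequence $\varepsilon\rightarrow0$. By Proposition \ref{prop: cone} and a diagonal argument, along another such sequence they converge to a half-plane bounded by $P$. Theorem \ref{thm: 1} part 2 shows that $u$ is standard.

Conversely, minimising the energy over all sections on $B_R\setminus P$ and letting $R\rightarrow\infty$ produces an entire minimiser. It is standard by the above, so all standard solutions are minimisers.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: 2} part 2]
By adding dummy variables, it is enough to treat $n=4$. Suppose that every entire minimiser in $\R^4$ is standard. Let $\Gamma\subset\R^4$ be a smoothly embedded real projective plane, and let $u_\varepsilon$ be global minimisers on its spanning bundle.

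For any $\varepsilon_j\rightarrow0$ and $p_j\in\Gamma$, the sections $u_{\varepsilon_j}(p_j+\varepsilon_j\,\cdot\,)$ subconverge, after rotations taking $T_{p_j}\Gamma$ to $P$, to a standard solution. By (\ref{eqn: nondegeneracy}) the limit has exactly one zero on the circle $\{r=1,\ y=0\}$, and this zero is transverse. Hence, for some small $\varepsilon$, the section $u_\varepsilon$ has exactly one zero on each normal circle of radius $\varepsilon$, and all of these zeros are transverse. Let $T$ be the open tubular neighbourhood of $\Gamma$ of radius $\varepsilon$. The zero set of $u_\varepsilon|_{\partial T}$ is then a smooth surface which projects diffeomorphically onto $\Gamma$.

The bundle is trivial outside a large ball. We may therefore extend $u_\varepsilon|_{\partial T}$ to a smooth section over $\R^4\setminus T$ which is transverse to the zero section and has no zeros near infinity. Its zero set is a compact three-manifold whose boundary is a projective plane. This is impossible, since the boundary of a compact three-manifold has even Euler characteristic.
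\end{proof}

\subsection{Limiting behaviour up to the boundary}

\begin{proof}[Proof of Theorem \ref{thm: 3} part 1]
Write $Z_j=Z(u_j)$ and fix a small $\delta>0$. As $\Gamma\subset\Sigma$, (\ref{eqn: flat point}) implies that $\nu\perp T_p\Gamma$. For $q\in\Gamma$ near $p$, let $\nu_q$ be the normalised projection of $\nu$ to the normal space of $\Gamma$ at $q$. By (\ref{eqn: flat point}) and the smoothness of $\Gamma$, we can choose $s>0$ such that the following holds for all large $j$ and all $q\in\Gamma\cap B_s(p)$: we have $|\nu_q-\nu|\leq\delta$, and $u_j(q+\varepsilon_j\,\cdot\,)$ is $\delta$-flat in $B_{s/\varepsilon_j}$ in direction $\nu_q$, in coordinates for which $T_q\Gamma=P$. By (\ref{eqn: height}),
\begin{equation}\label{eqn: scaled height}
|(x-q)\cdot\nu|\leq C\delta|x-q|+C(\varepsilon_j|x-q|)^{1/2}\quad\text{for }x\in Z_j\cap B_s(q),
\end{equation}
where $C$ is dimensional.

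It suffices to show that any sequence of points $x_j\in Z_j\cap B_{s/4}(p)$, with $j\rightarrow\infty$, has a subsequence along which $Z_j$ has the stated form near $x_j$, with normal at $x_j$ within $C\delta$ of $\pm\nu$. Let $q_j$ be a nearest point of $\Gamma$ to $x_j$, and let $r_j=|x_j-q_j|$. We will magnify at scale $\varepsilon_j$. A limiting minimiser changes sign near each of its zeros off the boundary, by the strong maximum principle, so these zeros are limits of zeros.

\bigskip

Suppose first that $r_j/\varepsilon_j\rightarrow\infty$. The ball $B_{r_j}(x_j)$ avoids $\Gamma$, and by (\ref{eqn: scaled height}) the zeros in it satisfy $|(x-x_j)\cdot\nu|\leq C\delta r_j$ for large $j$. By the two parts of Lemma \ref{lem: interior}, branches of $u_j(x_j+\varepsilon_j\,\cdot\,)$ subconverge in $C^2_{\mathrm{loc}}$ to $\pm g(x\cdot\tilde\nu)$, with $|\tilde\nu-\nu|\leq C\delta$. The assertion follows from the implicit function theorem.

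\bigskip

Suppose instead that $r_j/\varepsilon_j$ is bounded. Then $u_j(q_j+\varepsilon_j\,\cdot\,)$ subconverges, after a rotation, to an entire minimiser, which by (\ref{eqn: scaled height}) is $C\delta$-flat in all large balls. If $C\delta\leq\delta_0$, it is standard by Theorem \ref{thm: 1} part 2. By (\ref{eqn: scaled height}) again, the normal $\tilde\nu$ to its nodal half-hyperplane is within $C\delta$ of $\pm\nu$.

Let $A_j$ and $A$ be the coefficients given by Proposition \ref{prop: expansion} for the magnified solutions and their limit. By (\ref{eqn: nondegeneracy}), $A$ is a non-zero constant. The error in (\ref{eqn: expansion}) is uniform in $j$, and the solutions converge at each fixed $r>0$, so $A_j\rightarrow A$ locally uniformly. By Proposition \ref{prop: expansion} part 2, in a sufficiently thin fixed tube the magnified nodal sets are $C^1$ hypersurfaces with boundary, with normal within $\delta$ of $\pm\tilde\nu$. Outside this tube the assertion follows from $C^1$ convergence and (\ref{eqn: nondegeneracy}).
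\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: 3} part 2]
By the interior gradient estimate, each zero of $u_\varepsilon$ at distance at least $2\varepsilon$ from $\Gamma$ carries a definite amount of energy in the ball of radius $\varepsilon$ around it. Hence $Z(u_\varepsilon)$ is compact. It lies in the convex hull of $\Gamma$, for otherwise it would have a supporting plane disjoint from $\Gamma$, contrary to Lemma \ref{lem: support}.

Thus any sequence $\varepsilon_j\rightarrow0$ has a subsequence along which $Z(u_{\varepsilon_j})$ converges to a compact set $\Sigma$. By (F3), $\Sigma\setminus\Gamma$ is a smooth surface, so the argument of the first case above applies in a small ball around each of its points. Now let $p\in\Gamma$. By a diagonal argument and (F3), any limit of $(\Sigma-p)/s$ as $s\rightarrow0$ is, after a rotation, a minimising interface. By Proposition \ref{prop: cone} and a second diagonal argument, one such limit is a half-plane. So (\ref{eqn: flat point}) holds at $p$, and part 1 applies. Covering $\Sigma$ by finitely many of these neighbourhoods shows that $Z(u_{\varepsilon_j})$ is a $C^1$ surface with boundary $\Gamma$ for large $j$. As the sequence was arbitrary, this holds for all small $\varepsilon$.
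\end{proof}

\appendix

\section{Expansion at the boundary}\label{sec: expansion}

Expansions of the following kind are well known for two-valued harmonic functions (see e.g.~\cite{D21}); we include a proof of the uniform version used above. We work in Fermi coordinates $(z,y)$ near a point of $\Gamma$, so that $y$ parametrises $\Gamma$ and $r=|z|$ is the distance to $\Gamma$. The size of the neighbourhood and the constants in part 1 depend only on $n$ and on bounds for finitely many derivatives of a local graph representation of $\Gamma$.

\begin{prop}\label{prop: expansion}
Let $u$ be a solution with $\varepsilon=1$. Then, near a point of $\Gamma$:
\begin{enumerate}
\item There is a complex valued function $A$, with $\|A\|_{C^{1/2}}\leq C$, such that for each $y_0$ the section $w=u-\im(A(y_0)z^{1/2})$ satisfies
\begin{equation}\label{eqn: expansion}
|w|+r|\nabla w|\leq Cr\quad\text{on }\{y=y_0\}.
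\end{equation}

\item If $|A|\geq m>0$, then there is $r_0=r_0(m)>0$ such that $Z\cap\{r<r_0\}$ is a $C^1$ hypersurface with boundary $\Gamma$. Writing $A=|A|e^{-i\vartheta_0/2}$, its unit normal is within $C(m)r^{1/2}$ of $\pm(ie^{i\vartheta_0(y)},0)$.
\end{enumerate}
\end{prop}

\begin{proof}
Interior estimates give $|\nabla^ku|\leq Cr^{-k}$ for $k=1,2$. The Euclidean Laplacian differs from $\Delta_0=\Delta_z+\Delta_\Gamma$ by terms of the form $O(r)\nabla^2+O(1)\nabla$, so $|\Delta_0u|\leq C/r$. Only half-integer Fourier modes in $\theta$ occur in $u$, and we write
$$u=\im\big(f(r,y)e^{i\theta/2}\big)+v,$$
where $v$ contains the modes of modulus at least $\frac32$. Both terms are bounded, and $\Delta_0$ applied to either is $O(1/r)$.

For $F=r^{-1/2}f$ this reads
$$\Big|\partial_r^2F+\frac2r\partial_rF+\Delta_\Gamma F\Big|\leq Cr^{-3/2}.$$
The operator on the left is the Laplacian of $\R^3\times\Gamma$, acting on functions which are radial in the first factor. Since $|F|\leq Cr^{-1/2}$, cutting off at $r=\sigma$ produces an error $O(\sigma^{1/2})$, so the inequality holds in the sense of distributions across $\{r=0\}$. The integral of $r^{-3/2}$ over any ball of radius $t$ in this $(n+1)$-dimensional space is at most $Ct^{n+1-3/2}$. The standard bounds for the Green's function and its gradient then give $\|F\|_{C^{1/2}}\leq C$. We set $A(y)=F(0,y)$.

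Where it is positive, $M=\|v\|_{L^2(0<\theta<2\pi)}$ satisfies
$$\Big(\Delta_0-\frac{9}{4r^2}\Big)M\geq-\frac Cr,\qquad\text{whereas}\qquad\Big(\Delta_0-\frac{9}{4r^2}\Big)r=-\frac{5}{4r}.$$
On a small fixed cylinder around $(0,y_0)$ we compare $M$ with $C_1r+C_2|y-y_0|^2-\sigma\log r$, choosing first $C_2$ and then $C_1$ large. Letting $\sigma\rightarrow0$ gives $M(r,y_0)\leq C_1r$.

It follows that, on the ball of radius $r/2$ around a point $(z,y_0)$, the section $w$ has root mean square $O(r)$ and satisfies $|\Delta_0w|\leq C/r$. Interior estimates give (\ref{eqn: expansion}).

\bigskip

For part 2, (\ref{eqn: expansion}) shows that
$$r^{-1/2}u=|A|\sin\frac{\theta-\vartheta_0}{2}+O(r^{1/2})$$
in $C^1$ as a function of $\theta$. Each small normal circle thus contains exactly one zero, at $\theta=\vartheta(r,y)=\vartheta_0(y)+O(r^{1/2})$. At this zero $|\partial_\theta u|\geq cr^{1/2}$ and $|\partial_ru|+|\nabla_yu|\leq C$. Hence $\vartheta$ is smooth for $r>0$, with $|\nabla\vartheta|\leq Cr^{-1/2}$. The map $(r,y)\mapsto(re^{i\vartheta(r,y)},y)$ is therefore a $C^1$ embedding up to $r=0$, with the stated normal.
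\end{proof}

\section{A stable triple junction}\label{sec: stable}

No Jacobi field on $L$ can have a sign, so the usual criterion for stability is not available. We instead split the problem by reflection into two Dirichlet problems on slit planes, a device familiar from Aharonov--Bohm operators with half-integer flux (see e.g.~\cite{BHH09}), and find a positive Jacobi field for each.

\begin{proof}[Proof of Theorem \ref{thm: 2} part 3]
It suffices to treat $n=2$. Write $S=S_{2\pi/3}$, and recall that $Y>0$ in $S$, that $Y$ is odd in $\theta$, and that $Y(r,\theta+\frac{2\pi}3)=-Y(r,\theta)$.

For $e\in\overline S$, Lemma \ref{lem: comparison} gives $Y\leq Y(\,\cdot\,+e)$ in $S$. Hence $\partial_eY\geq0$ for all such $e$, and so, wherever $\nabla Y\neq0$,
$$\arg\nabla Y\in[\tfrac\pi6,\tfrac\pi2]\quad\text{for }0\leq\theta\leq\tfrac{2\pi}3.$$
Next take a line parallel to the bisector of $S$, with reflection $\mathcal R$, and let $D$ be the part of $S$ which it separates from the bisector. Then $D\subset\mathcal RS$, and Lemma \ref{lem: comparison} gives $Y\leq Y\circ\mathcal R$ in $D$. Thus $Y$ is non-decreasing towards the bisector, and
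$$\arg\nabla Y\in[\tfrac\pi3,\tfrac\pi2]\quad\text{for }0\leq\theta\leq\tfrac\pi3.$$
Increasing $\theta$ by $\frac{2\pi}3$ rotates $\nabla Y$ by $\frac{2\pi}3-\pi=-\frac\pi3$. Since $\partial_2Y$ is even in $\theta$, we conclude that
$$\begin{cases}
\partial_1Y\geq0 & \text{for }0<\theta<2\pi,\\
\partial_2Y\geq0 & \text{for }-\pi<\theta<\pi.
\end{cases}$$
Both functions solve $\Delta J=W''(Y)J$ and neither vanishes identically, so they are positive on these slit planes. If $J$ is either of them, and $\varphi$ has compact support in the corresponding slit plane, then
$$Q(\varphi)=\int|\nabla\varphi|^2+W''(Y)\varphi^2\,dx=\int J^2\,|\nabla(\varphi/J)|^2\,dx\geq0.$$
By density, $Q\geq0$ on $H^1_0$ of each slit plane.

Now let $\varphi$ be a smooth section with compact support in $\R^2\setminus\{0\}$, and let $\varphi_o$ and $\varphi_e$ be its odd and even parts in $\theta$. As $\varphi(r,\theta+2\pi)=-\varphi(r,\theta)$, the section $\varphi_o$ vanishes at $\theta=0$ and $\theta=2\pi$, while $\varphi_e$ vanishes at $\theta=\pm\pi$. Since $W''(Y)$ is even in $\theta$, we obtain $Q(\varphi)=Q(\varphi_o)+Q(\varphi_e)\geq0$.
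\end{proof}

\end{document}
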